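\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\calS}{\mathcal{S}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frt}{\mathfrak{t}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Brk}{Brk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Syz}{Syz}

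\newcommand{\exampleend}{\,\hfill$\spadesuit$}
\newcommand{\remarkend}{\,\hfill$\clubsuit$}

\begin{document}
\title[On the strength of composite polynomials]{On the strength of composite polynomials\\ and projective spaces on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strength of a form is the least number of reducible forms that add up to it, and its Birch rank is the codimension of its singular locus. We prove that, in characteristic zero, substituting a regular sequence of forms of arbitrary degrees into a form divides its Birch rank by at most $3$, and that the strength of the result is at least a quarter of the original Birch rank. Both constants are optimal, and no such bounds exist in positive characteristic. We also show that a nonconstant morphism from $\bbP^n$ to a smooth nonlinear hypersurface of dimension $m$ forces $3n\leq 2m+1$. For quadrics this condition is also sufficient. The proofs rest on a height inequality for non-minimal syzygies which holds in every Noetherian local ring.
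\end{abstract}
\maketitle

\section{Introduction and main results}

Writing a form as a short sum of products is a way of finding special subvarieties of the hypersurface it defines. Throughout, $\Bbbk$ is an algebraically closed field of characteristic zero and $\calS=\Bbbk[x_0,\ldots,x_n]$ carries the standard grading. The zero polynomial counts as a form of every degree.

The \emph{strength} $\str(f)$ of a form $f$ of degree at least $2$ is the least $r\geq0$ for which
\begin{equation}\label{eq:strength}
f=g_1h_1+\ldots+g_rh_r
\end{equation}
with forms $g_i,h_i$ of positive degree. Up to a shift by one, this is the invariant behind Ananyan and Hochster's proof of Stillman's conjecture \cite{AH}. Bik and Oneto \cite{BO} conjectured that for a general form the $g_i$ in a shortest expression can be taken linear, and they proved this in degrees up to $7$ and in degree $9$. Ballico, Bik, Oneto and Ventura \cite{BBOV} then proved it in all degrees. So the strength of a general form is known.

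Far less is known for forms with a prescribed structure. Apart from arguments designed for particular polynomials, as in \cite{GGIL,CZ}, lower bounds come from the \emph{Birch rank} $\Brk(f)$, the codimension of the singular locus of the affine cone $\{f=0\}$. For $f$ of degree $d$ one has
\begin{equation}\label{eq:strBrk}
\tfrac12\Brk(f)\leq\str(f)\leq(d-1)\Brk(f).
\end{equation}
The first inequality is elementary \cite[Example~3.3]{BO} and the second is due to Kazhdan, Lampert and Polishchuk \cite{KLP}.

In this paper we consider \emph{composite} polynomials $F(g)=F(g_1,\ldots,g_N)$, where the $g_i$ are forms. How much of the complexity of $F$ survives the substitution? Suppose that the $g_i$ form a regular sequence, but are otherwise arbitrary. In characteristic $p$ nothing need survive, because
\begin{equation}\label{eq:frobenius}
x_1^px_2^p+\ldots+x_{2r-1}^px_{2r}^p=(x_1x_2+\ldots+x_{2r-1}x_{2r})^p.
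\end{equation}
Our main results say that in characteristic zero a fixed proportion always survives, whatever the degrees of $F$ and of the $g_i$, and they determine this proportion. We allow $F$ to be inhomogeneous, in which case its Birch rank is measured at the origin; see Definition~\ref{def:birch}.

\begin{theorem}\label{thm:main}
Let $F\in\Bbbk[y_1,\ldots,y_N]$ have no terms of degree $\leq1$. Let $g_1,\ldots,g_N\in\calS$ be forms of positive degree which generate an ideal of height $N-c$. Then
\[
\Brk(F(g))\geq\frac{\Brk(F)-3c}{3}.
\]
If $F(g)$ is homogeneous, then moreover
\[
\str(F(g))\geq\frac{\Brk(F)-3c}{4}.
\]
\end{theorem}

For every $c\geq 0$, each bound is attained for arbitrarily large values of $\Brk(F)$; see Section~\ref{sec:birch}. For a form $F$ of degree $d$ and a regular sequence of forms of a common degree, the theorem and \eqref{eq:strBrk} give $\str(F)\geq\str(F(g))\geq\str(F)/(4d-4)$.

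Taking for $F$ a nondegenerate quadric, we find that \emph{any} expression \eqref{eq:strength} gives a lower bound for the strength, and that the factors in an expression of zero are far from being a regular sequence.

\begin{corollary}\label{cor:products}
Let $f$ be as in \eqref{eq:strength} and let $h$ be the height of $(g_1,h_1,\ldots,g_r,h_r)$. Then $\str(f)\geq\frac34h-r$. In particular, if $f=0$, then $h\leq\lfloor4r/3\rfloor$. The latter bound is attained for every $r$.
\end{corollary}

We turn to the geometric meaning of the theorem. A smooth hypersurface $X$ of dimension $m$ and degree $d\geq2$ contains no linear space of dimension greater than $m/2$; see \cite[Example~2.5]{BO}. It is natural to ask the same question for nonlinear images of projective spaces. Lazarsfeld \cite{Laz} proved that a smooth variety onto which $\bbP^n$ maps finitely is itself $\bbP^n$. So for $n\geq2$ a nonconstant morphism $\bbP^n\to X$ forces $m\geq n+1$. For quadrics see also the work of Paranjape and Srinivas \cite{PS}.

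Morphisms from $\bbP^n$ to homogeneous varieties of larger dimension have been studied since Tango \cite{Tango}, mostly by comparing cohomology rings; see \cite{NO,BP,FR}. For quadrics, an argument which is insensitive to the characteristic cannot go far, since in characteristic $2$ every odd-dimensional smooth quadric is a finite image of a projective space. Such a morphism on $\bbP^5$ gives rise to Tango's rank-two bundle \cite{Faenzi}. Morphisms of low degree from $\bbP^2$ to quadrics and cubics were described by Koll\'ar \cite{Kollar} and Sheppard \cite{Sheppard}, and the range where $m$ is very large compared with $n$ is treated in \cite{Mishra}. We are not aware of an earlier improvement of the bound $m\geq n+1$ for quadrics.

\begin{theorem}\label{thm:morphisms}
Let $n\geq1$ and let $X\subseteq\bbP^{m+1}$ be a smooth hypersurface of degree $d\geq2$.
\begin{enumerate}
\item If $d=2$, then a nonconstant morphism $\bbP^n\to X$ exists if and only if $3n\leq2m+1$.
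\item If $d\geq3$ and a nonconstant morphism $\bbP^n\to X$ exists, then $m\geq2n-\lfloor n/(d-1)\rfloor$. In particular, $3n\leq 2m$.
\end{enumerate}
\end{theorem}

For instance, every morphism from $\bbP^4$ to a smooth quadric of dimension $5$ is constant. In Proposition~\ref{prop:construction} we construct examples in every degree with $m=2n-\lfloor(n+1)/d\rfloor$. It follows that $\bbP^n$ maps nontrivially to some smooth hypersurface of degree $d$ and dimension less than $2n$ exactly when $n\geq d-1$. For $d\geq3$ and large $n$ a gap remains between the bound and the examples, and we do not close it. Table~\ref{table:values} lists the first values.

\begin{table}[h]
\begin{tabular}{c|cccccccc}
$n$ & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8\\
\hline
$d=2$ & 1 & 3 & 4 & 6 & 7 & 9 & 10 & 12\\
$d=3$ & 2 & 3 & 5 & 6 or 7 & 8 & 9 or 10 & 11 or 12 & 12 or 13\\
$d=4$ & 2 & 4 & 5 & 7 & 9 & 10 or 11 & 12 & 14\\
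$d=5$ & 2 & 4 & 6 & 7 & 9 & 11 & 13 & 14 or 15
\end{tabular}
\medskip
\caption{The least dimension of a smooth hypersurface of degree $d$ which receives a nonconstant morphism from $\bbP^n$.}\label{table:values}
\end{table}

Theorem~\ref{thm:main} also gives a statement of Bertini type in which nothing is assumed to be general.

\begin{corollary}\label{cor:preimages}
Let $X\subseteq\bbP^n$ be a smooth hypersurface of degree at least $2$ and let $\varphi\colon\bbP^n\to\bbP^n$ be any nonconstant morphism. Then the singular locus of the scheme $\varphi^{-1}(X)$ has codimension at least $(n+1)/3$ in $\bbP^n$. This scheme is reduced if $n\geq3$, integral if $n\geq4$, and normal if $n\geq6$. None of these three thresholds can be lowered.
\end{corollary}

Our approach is algebraic. For a sequence $a=(a_1,\ldots,a_N)$ in a ring $R$, we write $(a)$ for the ideal it generates and $\Syz(a)=\{\xi\in R^N\mid\sum_ia_i\xi_i=0\}$ for its module of syzygies. If $F(g)=0$, then the partial derivatives of $g$ are syzygies of $(\nabla F)(g)$. By Euler's formula, $g$ itself is then a non-minimal syzygy, up to rescaling its entries. The key inequality shows that this is very restrictive.

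\begin{theorem}\label{thm:key}
Let $(R,\frm)$ be a Noetherian local ring and let $a,b\in R^N$. Suppose that $b\in\frm\Syz(a)$ and $(a)\subseteq(b)$. Then
\[
\hgt(a)+2\hgt(b)\leq2N.
\]
\end{theorem}

The closest earlier result we know is the generalized principal ideal theorem of Eisenbud and Evans \cite{EE} and Bruns \cite{Bruns}. For a nonzero sequence $a$ in a domain, it deduces from $b\in\frm\Syz(a)$ that $\hgt(b)\leq N-1$.

\subsection*{Structure of the paper}
Section~\ref{sec:birch} defines the Birch rank and shows that Theorem~\ref{thm:main} is sharp. Section~\ref{sec:construction} constructs morphisms to smooth hypersurfaces, and Section~\ref{sec:koszul} collects the facts on Koszul homology that we need. In Section~\ref{sec:proofMain} we derive the main results from Theorem~\ref{thm:key} and from a graded refinement of it, Lemma~\ref{lemma:graded}. These two inequalities are proved in Section~\ref{sec:key}.

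\section{The Birch rank and strength of a composite polynomial}\label{sec:birch}

\begin{definition}\label{def:birch}
Let $F$ be a polynomial with no terms of degree $\leq1$. The \textbf{Birch rank} $\Brk(F)$ is the height of the ideal generated by the partial derivatives of $F$ in the local ring at the origin.
\end{definition}

For a form this agrees with the definition in the introduction. We have $\Brk(0)=0$, the Birch rank of a quadric is its rank, and a form in $N$ variables has Birch rank $N$ exactly when it defines a smooth hypersurface in $\bbP^{N-1}$. If $F$ and $G$ involve disjoint sets of variables, then the critical locus of $F+G$ is the product of those of $F$ and $G$. So in this case
\begin{equation}\label{eq:additive}
\Brk(F+G)=\Brk(F)+\Brk(G).
\end{equation}
In the following examples, $x_i,x_i',x_i''$ denote distinct variables of $\calS$.

\begin{example}\label{example:birch}
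Let $0\leq c\leq k$ and $F=\sum_{i=1}^k(y_iy_i'-(y_i'')^2)$, so that $\Brk(F)=N=3k$. Substitute
\[
y_i=x_i^2,\qquad y_i'=(x_i')^2,\qquad y_i''=\begin{cases}x_ix_i'&\text{if }i\leq c,\\ x_ix_i'+(x_i'')^2&\text{if }i>c.\end{cases}
\]
These forms generate an ideal of height $3k-c$, and
\[
F(g)=-\sum_{i>c}(x_i'')^2\left(2x_ix_i'+(x_i'')^2\right).
\]
This form is singular along the subspace $\{x_{c+1}''=\ldots=x_k''=0\}$ of codimension $k-c$. So the first bound of Theorem~\ref{thm:main} is attained.\exampleend
\end{example}

\begin{example}\label{example:strength}
Let $F=\sum_{i=1}^{2s}y_iy_i'$, so that $\Brk(F)=4s$, and substitute the regular sequence $y_i=x_i^2$, $y_i'=(x_i')^2$. Then $F(g)=\sum_{i=1}^{2s}(x_ix_i')^2$. A sum of two squares is reducible, so $\str(F(g))\leq s$. Hence the second bound of Theorem~\ref{thm:main} is attained for $c=0$. To attain it for any $c$, add in new variables the case $k=c$ of Example~\ref{example:birch}.\exampleend
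\end{example}

\begin{remark}
The characteristic enters the proof of the first inequality of Theorem~\ref{thm:main} only through Euler's formula for the $g_i$. So this inequality remains true in characteristic $p$ when the degrees of the $g_i$ are prime to $p$. By \eqref{eq:frobenius}, this condition cannot be dropped. We do not know whether the inequality holds in characteristic zero for inhomogeneous $g_i$ vanishing at the origin.\remarkend
\end{remark}

\section{Projective spaces on smooth hypersurfaces}\label{sec:construction}

Let $n\geq1$ and let $X=\{F=0\}\subseteq\bbP^{N-1}$ be a hypersurface of dimension $m=N-2$. A nonconstant morphism $\bbP^n\to X$ is given by forms $g_1,\ldots,g_N\in\calS$ of a common degree $e\geq1$ such that
\begin{equation}\label{eq:morphism}
F(g)=0\qquad\text{and}\qquad\hgt(g)=n+1.
\end{equation}
Conversely, any such forms define a nonconstant morphism.

\begin{proposition}\label{prop:construction}
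Let $n\geq1$, $d\geq2$ and $m\geq2n-\lfloor(n+1)/d\rfloor$. Then there is a nonconstant morphism from $\bbP^n$ to some smooth hypersurface of degree $d$ and dimension $m$.
\end{proposition}
\begin{proof}
First take $n+1=d$. Let $F_0=y_1\cdots y_d-y_0^d$ and
\[
F_1=F_0+z_1G_1+\ldots+z_{d-2}G_{d-2},
\]
where the $G_j$ are general forms of degree $d-1$ in the $2d-1$ variables $y_i,z_j$. By Bertini's theorem, a singular point of $\{F_1=0\}$ satisfies $z=0$. It is then a singular point of $\{F_0=0\}\subseteq\bbP^d$ at which all $G_j$ vanish. The singular locus of $\{F_0=0\}$ is given by the vanishing of $y_0$ and of two of $y_1,\ldots,y_d$. It has dimension $d-3$, so the $d-2$ general forms $G_j$ have no common zero on it. Hence $F_1$ defines a smooth hypersurface. The substitution
\[
y_0=x_0\cdots x_{d-1},\qquad y_i=x_{i-1}^d\quad(1\leq i\leq d),\qquad z_j=0
\]
satisfies \eqref{eq:morphism}.

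In general, write $n+1=kd+j$ with $0\leq j<d$. Divide the variables of $\calS$ into $k$ groups of size $d$ and $j$ single variables. For each group take a copy of $F_1$ with the substitution above. For each single variable $x$ take a copy of $y^d-(y')^d$ with the substitution $y=y'=x^d$. This uses $2(n+1)-k\leq m+2$ variables. For each of the remaining variables $y$, take $y^d$ with the substitution $y=0$. The sum of all these forms defines a smooth hypersurface by \eqref{eq:additive}, and \eqref{eq:morphism} holds.
\end{proof}

\begin{remark}
For $(n,d)=(1,2)$ this is the parametrization of a conic. For $(n,d)=(2,3)$ it is the morphism $(x_0x_1x_2:x_0^3:x_1^3:x_2^3:0)$ to a cubic threefold, which appears in \cite[Theorem~2]{Sheppard}.\remarkend
\end{remark}

\section{Heights and Koszul homology}\label{sec:koszul}

For a sequence $a=(a_1,\ldots,a_N)$ in a commutative ring $B$, let $H_q(a;B)$ be the $q$-th homology of its Koszul complex. We use two published results. The first one does not require $B$ to be Noetherian.

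\begin{theorem}[{\cite[Theorem 1.6.16]{BH}}]\label{thm:depth}
If the ideal $(a)$ contains a regular sequence of length $h$, then $H_q(a;B)=0$ for all $q>N-h$.
\end{theorem}

\begin{theorem}[Hochster and Huneke \cite{HH92,HH95}, Andr\'e \cite{Andre}]\label{thm:bigCM}
For every Noetherian local ring $(R,\frm)$ there is a commutative $R$-algebra $B$ with $\frm B\neq B$ such that every system of parameters of $R$ is a regular sequence on $B$.
\end{theorem}

A proper ideal of $R$ of height $h$ contains $h$ elements which are part of a system of parameters. So its extension to $B$ contains a regular sequence of length $h$.

\begin{remark}
If $R$ is Cohen--Macaulay, then one can take $B=R$. This is the only case needed for the bound on the strength in Theorem~\ref{thm:main}, for Corollary~\ref{cor:products} and for Theorem~\ref{thm:morphisms}.\remarkend
\end{remark}

We also need a standard degree bound.

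\begin{lemma}\label{lemma:topdegree}
Let $b_1,\ldots,b_N\in\calS$ be forms of degree $e\geq1$ with $\hgt(b)=n+1$, and give the generators of the Koszul complex degree $e$. Then $H_q(b;\calS)$ vanishes in all degrees greater than $qe+(n+1)(e-1)$.
\end{lemma}
\begin{proof}
After an invertible linear change of the $b_i$, we may assume that $b_1,\ldots,b_{n+1}$ is a regular sequence. Then $H_q(b;\calS)\cong H_q(b_{n+2},\ldots,b_N;\calS/(b_1,\ldots,b_{n+1}))$, and the complete intersection on the right has top degree $(n+1)(e-1)$.
\end{proof}

\section{Proof of the main results}\label{sec:proofMain}

In this section we assume Theorem~\ref{thm:key} and the following graded refinement.

\begin{lemma}\label{lemma:graded}
Let $d\geq3$ and $e\geq1$. Let $a,b\in\calS^N$ be sequences of forms of degrees $(d-1)e$ and $e$, respectively, such that $(a)\subseteq(b)$ and $\hgt(a)=n+1$. Suppose that $b=\sum_{j=0}^nx_j\xi_j$, where the $\xi_j\in\Syz(a)$ have entries of degree $e-1$. Then
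\[
N\geq2(n+1)-\left\lfloor\frac{n}{d-1}\right\rfloor.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $f=F(g)$ and $\rho=\Brk(f)$. Let $\calO$ be the localization of $\calS$ at the origin. Choose a prime $\frp\subseteq\calO$ of height $\rho$ which contains all partial derivatives of $f$, and let $R=\calO/\frp$, with maximal ideal $\frm$. Put
\begin{equation}\label{eq:abxi}
a_i=\frac{\partial F}{\partial y_i}(g),\qquad b_i=\deg(g_i)\,g_i,\qquad \xi_j=\left(\frac{\partial g_1}{\partial x_j},\ldots,\frac{\partial g_N}{\partial x_j}\right).
\end{equation}
Since $F$ has no linear terms, we have $(a)\subseteq(g)=(b)$. The chain rule gives $\sum_ia_i\,\partial g_i/\partial x_j=\partial f/\partial x_j$, which is zero in $R$. So each $\xi_j$ is a syzygy of $a$ over $R$. Euler's formula gives $b=\sum_jx_j\xi_j\in\frm\Syz(a)$. Hence Theorem~\ref{thm:key} applies over $R$.

We estimate the two heights. The ring $R$ is a catenary local domain of dimension $n+1-\rho$. So every proper ideal $I\subseteq\calO$ satisfies
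\[
\hgt(IR)=\dim R-\dim R/IR\geq n+1-\rho-\dim\calO/I.
\]
By assumption, $\dim\calO/(b)=n+1-N+c$. Therefore $\hgt(bR)\geq N-c-\rho$. Next, the substitution $y_i\mapsto g_i$ induces a local homomorphism
\[
\Bbbk[y]_{(y)}\big/(\partial F/\partial y_1,\ldots,\partial F/\partial y_N)\longrightarrow\calO/(a).
\]
Its source has dimension $N-\Brk(F)$ and its closed fibre is $\calO/(b)$. The dimension of the target is at most the sum of the dimensions of these two rings, so $\dim\calO/(a)\leq n+1-\Brk(F)+c$. Therefore $\hgt(aR)\geq\Brk(F)-c-\rho$. Theorem~\ref{thm:key} now gives
\[
(\Brk(F)-c-\rho)+2(N-c-\rho)\leq2N,
\]
that is, $3\rho\geq\Brk(F)-3c$. This is the first inequality.

Suppose now that $f$ is homogeneous of strength $s$, say $f=\sum_{i=1}^sp_iq_i$. Consider
\[
F'=F-\sum_{i=1}^sz_iz_i',\qquad g'=(g_1,\ldots,g_N,p_1,q_1,\ldots,p_s,q_s),
\]
where the $z_i,z_i'$ are new variables. Then $F'(g')=0$, and $\Brk(F')=\Brk(F)+2s$ by \eqref{eq:additive}. The $N+2s$ entries of $g'$ generate an ideal of height $N+2s-c'$ with $c'\leq c+2s$. The first inequality, applied to $F'$ and $g'$, gives $\Brk(F)+2s\leq3c'\leq3c+6s$. So $4s\geq\Brk(F)-3c$.
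\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morphisms}]
Let $X=\{F=0\}$ and $N=m+2$, and suppose that $g$ satisfies \eqref{eq:morphism}. Then $\Brk(F)=N$ and $c=N-n-1$. Theorem~\ref{thm:main} gives $N\leq3(N-n-1)$, which is the inequality $3n\leq2m+1$. For integers $m$ and $n$, this inequality is equivalent to $m\geq2n-\lfloor(n+1)/2\rfloor$. All smooth quadrics of dimension $m$ are isomorphic, so Proposition~\ref{prop:construction} completes the proof of (1).

For (2), define $a$, $b$ and $\xi_j$ by \eqref{eq:abxi}. Since $F(g)=0$, the $\xi_j$ are syzygies of $a$ over $\calS$. Since $X$ is smooth and the $g_i$ have no common zero in $\bbP^n$, neither do the $a_i$. So Lemma~\ref{lemma:graded} applies and gives $m=N-2\geq2n-\lfloor n/(d-1)\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:products}]
Apply Theorem~\ref{thm:main} to $F=\sum_{i=1}^ry_iy_i'$, with $\Brk(F)=2r$ and $c=2r-h$. This gives both inequalities. For $r=1$ the bound on $h$ is attained by $x_0\cdot0=0$. For $r\geq2$ it is attained by Theorem~\ref{thm:morphisms}(1) with $m=2r-2$ and $n+1=\lfloor4r/3\rfloor$.
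\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:preimages}]
We have $\varphi^{-1}(X)=\{F(g)=0\}$ with $\Brk(F)=N=n+1$ and $c=0$. So $\Brk(F(g))\geq(n+1)/3$ and $\str(F(g))\geq(n+1)/4$. If $n\geq3$, the Birch rank is at least $2$, so $F(g)$ is squarefree. If $n\geq4$, the strength is at least $2$, so $F(g)$ is irreducible. If $n\geq6$, the Birch rank is at least $3$, so $\varphi^{-1}(X)$ is normal by Serre's criterion.

Example~\ref{example:birch} with $c=0$ gives a non-reduced preimage in $\bbP^2$ for $k=1$ and a non-normal one in $\bbP^5$ for $k=2$. Example~\ref{example:strength} with $s=1$ gives a reducible one in $\bbP^3$.
\end{proof}

\section{Proof of the key inequalities}\label{sec:key}

We prove Theorem~\ref{thm:key} and Lemma~\ref{lemma:graded} in a common setting. Let $B$ be a commutative ring and let $t_0,\ldots,t_J\in B$ generate a proper ideal $\frt$. Let $a,b\in B^N$ satisfy
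\begin{equation}\label{eq:setting}
b=\sum_jt_j\xi_j\quad\text{with }\xi_j=(\xi_{j1},\ldots,\xi_{jN})\in\Syz(a),\qquad a_i=\sum_kM_{ik}b_k\quad\text{with }M_{ik}\in B.
\end{equation}
In particular, $\sum_ia_ib_i=0$.

\begin{notation}
Let $\Lambda$ be the exterior algebra over $B$ on generators $\alpha_1,\ldots,\alpha_N$, $\beta_1,\ldots,\beta_N$ and $\theta_0,\ldots,\theta_J$. Let $\delta$ and $\partial$ be the $B$-linear antiderivations of $\Lambda$ given by
\[
\delta\alpha_i=a_i,\quad\delta\beta_i=b_i,\quad\delta\theta_j=0,\qquad\qquad\partial\alpha_i=\partial\beta_i=0,\quad\partial\theta_j=t_j,
\]
and put $\Delta=\delta+\partial$. Each of $\delta$, $\partial$ and $\Delta$ has square zero.

Let $\Lambda^{p,q}$ be spanned by the monomials with $p$ factors $\theta_j$ and $q$ factors among the $\alpha_i$ and $\beta_i$. Then $\delta$ has bidegree $(0,-1)$ and $\partial$ has bidegree $(-1,0)$. For $z\in\Lambda$ we write $z_{p,q}$ for its component in $\Lambda^{p,q}$, and $z_p=\sum_qz_{p,q}$. We call $z$ \emph{even} if $z_{p,q}=0$ whenever $p+q$ is odd. We say that $z$ has \emph{level} $\leq\ell$ if $z_p=0$ for all $p>\ell$.

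Let $\Lambda_\alpha$ be the subalgebra generated by the $\alpha_i$ and $\theta_j$, and let $\Lambda_\beta$ be the one generated by the $\beta_i$ and $\theta_j$. With respect to $\delta$ and the grading by $q$, the complexes $\Lambda_\alpha$, $\Lambda_\beta$ and $\Lambda$ are direct sums of copies of the Koszul complexes of $a$, of $b$ and of the concatenation $(a,b)$, respectively. There is one copy for each monomial in the $\theta_j$.
\end{notation}

Consider the elements
\[
u=\sum_ib_i\alpha_i,\qquad v=\sum_ia_i\beta_i,\qquad\omega=\sum_i\alpha_i\beta_i.
\]
They satisfy $\Delta u=\Delta v=0$ and $\Delta\omega=v-u$. We are interested in even elements $z\in\Lambda_\alpha$ and $z'\in\Lambda_\beta$ such that
\begin{align}
\Delta z&=uz,& z_0&\equiv1\mod\frt\Lambda,\label{eq:z}\\
\Delta z'&=-vz',& z'_{0,0}&\equiv1\mod\frt.\label{eq:zprime}
\end{align}
The proof has three steps. We first write down solutions of these equations. We then use the vanishing of Koszul homology to lower their levels. Finally, we show that the two levels cannot both be small.

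Any $w\in\Lambda$ of total degree $2$ is a sum of terms $w_\nu$, each of which is a scalar multiple of a different monomial. Define $\exp(w)=\prod_\nu(1+w_\nu)$. The element $\Delta w_\nu$ is a linear combination of the two generators which occur in $w_\nu$, so $(\Delta w_\nu)w_\nu=0$. The Leibniz rule therefore gives
\begin{equation}\label{eq:exp}
\Delta\exp(w)=\sum_\nu(\Delta w_\nu)\prod_{\mu\neq\nu}(1+w_\mu)=(\Delta w)\exp(w).
\end{equation}

\begin{lemma}\label{lemma:existence}
There are even elements $z\in\Lambda_\alpha$ and $z'\in\Lambda_\beta$ which satisfy \eqref{eq:z} and \eqref{eq:zprime}, and whose nonzero components all have bidegrees $(p,q)$ with $q\geq p$.
\end{lemma}
\begin{proof}
Put $w=\sum_{i,j}\xi_{ji}\theta_j\alpha_i$. By \eqref{eq:setting} we have $\delta w=0$ and $\partial w=u$, so $\Delta w=u$. Let $\pi\colon\Lambda\to\Lambda_\beta$ be the $B$-algebra homomorphism which fixes the $\beta_i$ and $\theta_j$ and sends $\alpha_i$ to $\sum_kM_{ik}\beta_k$. By \eqref{eq:setting}, it commutes with $\Delta$. So $w'=\pi(w+\omega)$ satisfies $\Delta w'=\pi(v)=v$. Take
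\[
z=\exp(w),\qquad z'=\exp(-w').
\]
Then $z_0=1$ and $z'_{0,0}=1$, and the differential equations follow from \eqref{eq:exp}. The claim on bidegrees holds because $w,w'\in\Lambda^{1,1}\oplus\Lambda^{0,2}$.
\end{proof}

\begin{lemma}\label{lemma:truncation}
Let $A$ be one of $\Lambda_\alpha$, $\Lambda_\beta$, $\Lambda$ and let $\eta\in A^{0,1}$ satisfy $\Delta\eta=0$. Let $\ell\geq0$ and $k$ be integers such that the homology of $(A,\delta)$ vanishes for $q>k$. Let $z\in A$ be even with $\Delta z=\eta z$, and suppose that every nonzero component $z_{p,q}$ with $p>\ell$ has $q>k$. Then there is an even $\tilde z\in A$ of level $\leq\ell$ with $\Delta\tilde z=\eta\tilde z$ and $\tilde z_0\equiv z_0$ modulo $\frt A$.
\end{lemma}
\begin{proof}
Since $\Delta\eta=0$ and $\eta^2=0$, the operator $\Delta-\eta$ has square zero. Suppose that $z$ does not have level $\leq\ell$. Among its nonzero components $z_{p,q}$, choose the one with $p$ maximal and, for this $p$, with $q$ minimal. Then $p>\ell$ and $q>k$. The component of bidegree $(p,q-1)$ of the equation $(\Delta-\eta)z=0$ reads
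\[
0=\delta z_{p,q}+\partial z_{p+1,q-1}-\eta z_{p,q-2}=\delta z_{p,q}.
\]
So $z_{p,q}=\delta y$ for some $y\in A^{p,q+1}$. Replace $z$ by
\begin{equation}\label{eq:step}
z-(\Delta-\eta)y=(z-z_{p,q})-\partial y+\eta y.
\end{equation}
This is again an even solution. The terms $\partial y$ and $\eta y$ have bidegrees $(p-1,q+1)$ and $(p,q+2)$, so the hypothesis on the components is preserved. Since $p\geq1$ and $\partial y\in\frt A$, the class of $z_0$ modulo $\frt A$ does not change. Each such step either lowers the maximal $p$, or keeps it and raises the corresponding minimal $q$. As $q\leq2N$, we reach level $\leq\ell$ after finitely many steps.
\end{proof}

\begin{lemma}\label{lemma:levels}
Let $z\in\Lambda_\alpha$ and $z'\in\Lambda_\beta$ be even solutions of \eqref{eq:z} and \eqref{eq:zprime}, of levels $\leq\ell$ and $\leq\ell'$ with $\ell,\ell'\geq0$. If the ideal $(b)$ contains a regular sequence of length $h$, then $\ell+\ell'\geq h$.
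\end{lemma}
\begin{proof}
Suppose that $\ell+\ell'<h$; in particular $h\geq1$. Put $Y=\exp(\omega)zz'$. All three factors are even, so
\[
\Delta Y=\big((v-u)+u-v\big)Y=0.
\]
The element $Y$ has level $\leq h-1$. Let $\tau=\prod_i\alpha_i\beta_i$, which is a basis of $\Lambda^{0,2N}$. Modulo $\frt\Lambda$ we have $Y_0\equiv z_0'\prod_i(1+\alpha_i\beta_i)$. Since $z_0'$ involves no $\alpha_i$, the coefficient of $\tau$ in $Y$ is congruent to $z'_{0,0}$, and hence to $1$, modulo $\frt$.

Let $Z$ be the part of $Y$ of total degree $2N$. The operator $\Delta$ is homogeneous for the total degree, so $\Delta Z=0$. Every nonzero component $Z_{p,q}$ has $q=2N-p>2N-h$. By Theorem~\ref{thm:depth}, applied to the sequence $(a,b)$ of length $2N$, the homology of $(\Lambda,\delta)$ vanishes for $q>2N-h$. So Lemma~\ref{lemma:truncation}, with $\eta=0$ and $k=2N-h$, yields an element $\tilde Z$ of level $\leq0$ with $\Delta\tilde Z=0$, in which the coefficient $\lambda$ of $\tau$ is still congruent to $1$ modulo $\frt$.

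The component of bidegree $(0,2N-1)$ of $\Delta\tilde Z=0$ says that $\lambda\,\delta\tau=0$. Hence $\lambda b_i=0$ for all $i$. The ideal $(b)$ contains a nonzerodivisor, so $\lambda=0$. Thus $1\in\frt$, which is a contradiction.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:key}}
Write $b=\sum_jt_j\xi_j$ with $t_j\in\frm$ and $\xi_j\in\Syz(a)$. Note that $(a)\subseteq(b)\subseteq\frm$. Let $B$ be an $R$-algebra as in Theorem~\ref{thm:bigCM}. The images of $a$, $b$, $t_j$ and $\xi_j$ satisfy \eqref{eq:setting}, and $\frt\subseteq\frm B$ is a proper ideal. Put
\[
\ell=N-\hgt(a),\qquad\ell'=N-\hgt(b),
\]
where the heights are taken in $R$. These numbers are nonnegative by Krull's height theorem. By Theorem~\ref{thm:depth}, the homology of $(\Lambda_\alpha,\delta)$ vanishes for $q>\ell$ and that of $(\Lambda_\beta,\delta)$ vanishes for $q>\ell'$.

Let $z$ and $z'$ be as in Lemma~\ref{lemma:existence}. Their nonzero components have $q\geq p$. So Lemma~\ref{lemma:truncation} applies to $z$ with $\eta=u$ and $k=\ell$, and to $z'$ with $\eta=-v$ and $k=\ell'$. We obtain even solutions of \eqref{eq:z} and \eqref{eq:zprime} of levels $\leq\ell$ and $\leq\ell'$. By Lemma~\ref{lemma:levels},
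\[
(N-\hgt(a))+(N-\hgt(b))\geq\hgt(b),
\]
which is the desired inequality.\qed

\subsection*{Proof of Lemma~\ref{lemma:graded}}
Take $B=\calS$ and $t_j=x_j$, and choose the $M_{ik}$ homogeneous of degree $(d-2)e$. Both $(a)$ and $(b)$ contain regular sequences of length $n+1$. As in the previous proof, there is an even solution of \eqref{eq:z} of level $\leq N-n-1$. Put $\ell'=\lfloor n/(d-1)\rfloor$. It suffices to find an even solution of \eqref{eq:zprime} of level $\leq\ell'$, because Lemma~\ref{lemma:levels} then gives $N-n-1+\ell'\geq n+1$.

Define a further grading on $\Lambda_\beta$, which we call the \emph{weight}, by giving $x_j$ and $\theta_j$ weight $1$ and $\beta_i$ weight $e$. Then $\delta$ and $\partial$ preserve the weight. The element $v$ and the element $w'$ from the proof of Lemma~\ref{lemma:existence} both have weight $de$. So $z'=\exp(-w')$ has the following property:
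\begin{equation}\label{eq:weights}
\text{every nonzero component $z'_{p,q}$ has $q\geq p$ and is homogeneous of weight $(p+q)de/2$.}
\end{equation}
We run the procedure from the proof of Lemma~\ref{lemma:truncation} on $z'$, with $\eta=-v$, always choosing $y$ homogeneous of the same weight as $z'_{p,q}$. Then $\partial y$ has weight $(p+q)de/2$ and $\eta y$ has weight $(p+q+2)de/2$. So the step \eqref{eq:step} preserves \eqref{eq:weights}.

It remains to check that $y$ exists, that is, that the $\delta$-cycle $z'_{p,q}$ is a boundary whenever $p>\ell'$. The coefficients of the monomials in the $\theta_j$ in $z'_{p,q}$ are Koszul $q$-cycles of $b$ of degree $(p+q)de/2-p$. We have $q\geq p$ and $d\geq3$, and $p>\ell'$ means that $p(d-1)\geq n+1$. Therefore
\begin{align*}
\frac{(p+q)de}{2}-p-qe&=p\big((d-1)e-1\big)+\frac{(q-p)(d-2)e}{2}\\
&\geq p(d-1)(e-1)+p(d-2)>(n+1)(e-1).
\end{align*}
By Lemma~\ref{lemma:topdegree} these cycles are boundaries. So the procedure continues until the level is $\leq\ell'$.\qed

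\begin{remark}
The ingredients of this section have familiar interpretations. The operator $\delta-u$ on the exterior algebra of the $\alpha_i$ is a Koszul matrix factorization of zero, in the sense of \cite{BGS}. The element $\exp(w)$ is modelled on the exponential of its Atiyah class. Multiplication by $\exp(\omega)$ is the standard identification of the tensor product of this factorization and its dual with the Koszul complex of $(a,b)$. The use of big Cohen--Macaulay objects to pass from heights to regular sequences goes back to Hochster, and it is also how the theorem of \cite{EE} was first proved.\remarkend
\end{remark}

\end{document}
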